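\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\Rt}{\widetilde{\mathcal R}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\eps}{\epsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
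\DeclareMathOperator{\End}{End}

\title{The halo conjecture for definite unitary groups\\ over the generic boundary of weight space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove both parts of the Coleman--Mazur--Buzzard--Kilford halo conjecture for definite unitary groups of any rank, over the generic part of the boundary of weight space. The prime is any odd split prime, and the residual representation is assumed to be adequate. Over a single region, independent of the slope, the eigenvariety is a disjoint union of pieces finite over weight space, and the Newton polygon of $U_p$ is exactly $v(T)$ times a fixed polygon. The proof combines a rigidity theorem for characteristic $p$ limits of trianguline representations with a maximum principle on the patched eigenvariety.
\end{abstract}

\tableofcontents

\section{Introduction}

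\subsection{Background and statement of main theorem}

The halo conjecture grew out of a question of Coleman and Mazur \cite{CM} and a computation of Buzzard and Kilford \cite{BK}. It makes two predictions about the eigencurve over a thin annulus $r<|T|<1$ in weight space. The curve should fall apart into pieces that are finite and flat over the annulus. On each piece, the slope of $U_p$ should be a constant multiple of $v(T)$. We prove both statements in arbitrary rank, over a generic set of directions of approach to the boundary.

Let $p$ be an odd prime that splits in an imaginary quadratic field $E$. Let $G/\Q$ be the unitary group of a definite Hermitian space of dimension $n\ge2$ over $E$, and fix a neat tame level. Following Ye \cite{Ye}, we let $\cW$ be a component of the space of characters of $(\Z_p^\times)^{n-1}$. It is an open polydisc with coordinates $T_1,\dots,T_{n-1}$. We put $|T|=\max_i|T_i|$ and $v(T)=\min_iv(T_i)$.

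Fix a maximal ideal of the tame Hecke algebra, with Galois representation $\bar\rho$. Let $\cZ\to\cW$ be the spectral variety of $U_p$ on the corresponding summand of the overconvergent forms, and let $a_p$ be the $U_p$-eigenvalue. We assume throughout that
\[
\bar\rho(G_{E(\zeta_p)})\text{ is adequate in the sense of \cite{Th}.}
\]
For $p\ge2(n+1)$ this just says that $\bar\rho|_{G_{E(\zeta_p)}}$ is absolutely irreducible.

Given a nonzero homogeneous $H\in\F_p[T_1,\dots,T_{n-1}]$, lift it to a homogeneous polynomial over $\Z_p$ and set
\[
\cW^H_{>r}=\{\,|T|>r,\ \ |H(T)|=|T|^{\deg H}\,\}\subset\cW.
\]
These are the weights near the boundary whose direction $(T_1:\dots:T_{n-1})$ reduces to a point outside the hypersurface $H=0$.

\begin{thm}\label{main}
There are a nonzero homogeneous $H$, a radius $r<1$ and an integer $N\ge1$ for which the following statements hold.
\begin{enumerate}
\item The part of $\cZ$ over $\cW^H_{>r}$ is a disjoint union of subspaces $Z_\alpha$, indexed by $\alpha\in\frac1N\Z_{\ge0}$, each finite and flat over $\cW^H_{>r}$.
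\item On $Z_\alpha$ we have $|a_p|=|T|^\alpha$.
\end{enumerate}
In particular, on $\cW^H_{>r}$ the Newton polygon of $U_p$ is $v(T)$ times a polygon that does not depend on the weight.
\end{thm}

The theorem does not specify $H$. We can also work along an explicitly given direction, provided that it satisfies an independence condition. The valuations $v(T_i)$ may then be unequal.

\begin{thm}\label{tube}
Let $g_1=T$, $g_2,\dots,g_{n-1}\in T\Z_p[[T]]$ and $g_n=0$. Suppose that the elements $(1+g_i)/(1+g_j)$, for $i<j$, are nontrivial and pairwise linearly independent in the $\Z_p$-module $1+T\F_p[[T]]$. Then for some $r<1$ and some integer $M$, the conclusions of Theorem~\ref{main} hold over
\[
\{\,|T_1|>r,\ \ |T_i-g_i(T_1)|\le|T_1|^M\text{ for all }i\,\}.
\]
\end{thm}

Both results follow from Theorem~\ref{general}, which treats all the operators $U_p^a$ at once and allows totally real base fields.

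\begin{rem}
We call a boundary point \emph{resonant} if the independence condition fails there. For $n\ge3$, locally algebraic weights of growing conductor accumulate only at resonant points. So our theorems do not describe the slopes at those weights, and we leave the conjecture open near resonant points. The constants in our theorems are not effective.
\end{rem}

Liu, Wan and Xiao \cite{LWX} proved the halo conjecture for definite quaternion algebras over $\Q$, and Diao and Yao \cite{DY} treated $GL_2/\Q$. Johansson and Newton \cite{JN2} and Ren and Zhao \cite{RZ} obtained decompositions for Hilbert modular forms with $p$ totally split. Liu, Truong, Xiao and Zhao \cite{LTXZ} determined the slopes for generic locally reducible $\bar\rho$. All of these results concern the local group $GL_2(\Q_p)$.

The closest earlier work in higher rank is \cite{Ye}. Ye bounds the Newton polygon by curves of order $x^{1+2/(n(n-1))}$, and separates each single slope from the others over a region that depends on the slope. She also explains why the argument of \cite{LWX}, which needs upper and lower bounds that touch, does not extend. We know of no earlier proof of either part of the conjecture for $n\ge3$.

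The idea of putting characteristic $p$ points on the boundary is Coleman's. It was carried out by Andreatta, Iovita and Pilloni \cite{AIP} and by Johansson and Newton \cite{JN}, and on the Galois side by Bellovin \cite{Be,Be2}.

\subsection{Proof outline}

Normalize valuations by $v(T)=1$. It suffices to show that the slopes have bounded denominators. Take a sequence of eigenforms, of arbitrary slopes, whose weights tend to a non-resonant boundary point. An ultraproduct gives a limit Galois representation $V$ over a large field of characteristic $p$. The central claim is that $V$ is defined over the completed algebraic closure of the field generated by its weight. The proof has three steps.

\begin{enumerate}
\item Near the boundary, a trianguline $(\phi,\Gamma)$-module splits into lines outside finitely many small discs, with bounds independent of the slope. Each positive root has its own discs, and non-resonance keeps them apart. Regluing by constants produces a torus of deformations, which we call twists.
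\item Every conjugate of $V$ by a small automorphism of the coefficient field that fixes the weight is a twist of $V$. So if the claim fails, a whole curve of twists satisfies the equations that cut the eigenvariety out of the patched eigenvariety.
\item Hecke eigenvalues stay in a fixed closed ball. A maximum principle then shows that no such curve exists.
\end{enumerate}

Finally, each slope is the sum of a term determined by $V$ and an integral combination of winding numbers, which bounds its denominator.

Several ingredients adapt known ideas. The splitting and its $p$-adic exponents are modelled on the theory of $p$-adic differential equations of Christol and Mebkhout. Twists are analogous to Goldman's twist flows, and the residue calculation in Step 2 is of Greenberg--Stevens type. We use the patched eigenvariety of Breuil, Hellmann and Schraen \cite{BHS}, which is built on \cite{six}.

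\section{Organization}

Section~\ref{eig} states the general theorem, recalls the patched eigenvariety, bounds the Hecke eigenvalues, and sets up limits. Sections~\ref{pg}, \ref{rig} and \ref{max} carry out Steps 1, 2 and 3 respectively. Section~\ref{geom} deduces the main theorems.

\section{Eigenvarieties near the boundary}\label{eig}

We formulate the general theorem in Section~\ref{wts}. The automorphic input is contained in Sections~\ref{patch} and \ref{apr}. Section~\ref{lims} collects three lemmas on passing to characteristic $p$.

\subsection{Boundary weights}\label{wts}

Let $F/F^+$ be a CM field in which $p$ splits completely, and let $G/F^+$ be the unitary group of a totally definite Hermitian space of dimension $n$. Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$. Fix a tame level and a residual representation $\bar\rho$ such that $\bar\rho(G_{F(\zeta_p)})$ is adequate, and let $\cE$ be the associated eigenvariety.

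For each place $\fp\mid p$ of $F^+$, a point of $\cE$ has a trianguline parameter $(\delta_1,\dots,\delta_n)$, where the $\delta_i$ are characters of $\Q_p^\times$. We usually omit $\fp$ from the notation. The weight $\kappa=(\kappa_i)$ agrees with $(\delta_i|_{\Z_p^\times})$ up to fixed algebraic characters. Put $\lambda_i=\delta_i(p)$. The eigenvalues of the integrally normalized operators $U_p^a$ are monomials in the $\lambda_i$. Other conventions invert or reorder the $\delta_i$, which affects nothing below.

Let $\Lambda$ be the Iwasawa algebra over $\cO$ of $\prod_\fp(\Z_p^\times)^n$, and let $\varpi\in\Lambda$ be one of the coordinates $T_i$. We always normalize valuations by
\[
v(\varpi)=1,\qquad|\cdot|=e^{-v}.
\]
A \emph{test field} is a complete algebraically closed valued field $K$ with a continuous homomorphism $\Lambda\to K$, called its weight, that respects this normalization. A weight defines a seminorm on $\Lambda$. We give the set of these seminorms the topology of pointwise convergence. Those that vanish on $p$ are the \emph{boundary points}.

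\begin{defn}
A boundary point $\kappa$ is \emph{non-resonant} if, for each $\fp$, the elements $\kappa_i(1+p)/\kappa_j(1+p)$ with $i<j$ are nontrivial and pairwise linearly independent over $\Z_p$ in the group of principal units.
\end{defn}

\begin{thm}\label{general}
Let $\kappa_0$ be a non-resonant boundary point. There are a neighborhood $\Omega$ of $\kappa_0$, an integer $N\ge1$, and elements $b_1,\dots,b_m\in\Lambda$ without zeros on $\Omega$, such that
\[
N\,v(\lambda_i)\in\Z\,v(b_1)+\dots+\Z\,v(b_m)
\]
for all $\fp$ and $i$, at every rigid point of $\cE$ with weight in $\Omega$.
\end{thm}

From now on $\kappa_0$ is fixed. In a test field with weight $\kappa_0$, we let $K_0$ be the smallest complete algebraically closed subfield containing the image of $\Lambda$.

\subsection{The patched eigenvariety}\label{patch}

To prove Theorem~\ref{general}, we may replace $F^+$ by a solvable totally real extension in which $p$ splits completely and which preserves the image of $\bar\rho|_{G_{F(\zeta_p)}}$. Indeed, classical points transfer to a definite unitary group over the larger field by base change and descent \cite{La}. They do so at a fixed tame level, because their conductors away from $p$ are bounded. An eigenvariety is the Zariski closure of its classical pairs (Galois representation, parameter), so all points transfer, with the same $\delta_i$.

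We may therefore assume that $F/F^+$ is unramified, that $G$ is quasi-split at all finite places, and that the level is hyperspecial at inert places. These are the hypotheses of \cite{BHS}.

Let $R_p$ be the completed tensor product of the universal framed deformation rings at the places above $p$. It is reduced and $\cO$-flat \cite{BIP}. By \cite[Th.~2.6, Th.~3.5, Prop.~3.7, Th.~3.21, \S4.1]{BHS}, we have the following.

\begin{enumerate}
\item[(P1)] There are a reduced $\cO$-flat complete local noetherian ring $R'$, a local map $S_\infty=\cO[[y]]\to R_\infty=R_p\widehat\otimes R'$ with $y$ a finite set of variables, and an $R_\infty$-module $M_\infty$ with a commuting action of $\prod_\fp GL_n(\Q_p)$. The module $M_\infty$ is finitely generated over $S_\infty[[\prod_\fp GL_n(\Z_p)]]$.
\item[(P2)] There is a reduced rigid space $\cX_\infty$ of pairs consisting of a point of $(\Spf R_\infty)^{\rm rig}$ and a parameter $\delta$. At each of its rigid points, the continuous dual of $M_\infty$ contains a nonzero locally analytic $R_\infty$-eigenvector. This vector is fixed by the upper unipotent integral matrices, has weight $\kappa$, and has nonzero $U_p$-eigenvalue.
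\item[(P3)] Each point of $\cE$ gives a point of $\cX_\infty$ with $y=0$ and the same $\delta$.
\item[(P4)] The space $\cX_\infty$ is a union of irreducible components of the product of the trianguline variety with $(\Spf R')^{\rm rig}$. The pairs $(V,\delta)$, with $\delta$ regular and $V$ trianguline of parameter $\delta$, form a smooth dense Zariski open subspace $\cT$ of the trianguline variety.
\end{enumerate}

The description of $\cT$ also holds for points with values in a test field. This is because the $\Hom$ and $\mathrm{Ext}$ groups that parametrize triangulations come from perfect complexes \cite{KPX}, which commute with extension of the field. Regularity of $\delta$ is automatic near $\kappa_0$.

Let $\cX\subset\cX_\infty$ be the dense open subspace lying over $\cT$. After enlarging $\cO$, it is a union of products
\begin{equation}\label{prod}
\cT'\times(\Spf R'/\fq)^{\rm rig},
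\end{equation}
where $\cT'$ is a connected component of $\cT$ and $\fq$ is a minimal prime of $R'$.

\subsection{A bound on Hecke eigenvalues}\label{apr}

\begin{prop}\label{bound}
There is $c>0$ such that $v(x)\ge c$ for all $x\in\fm_{R_\infty}$, at every point of $\cX_\infty$ where the weight is close enough to $\kappa_0$ and $|y|$ is small enough.
\end{prop}

\begin{proof}
By density we need only treat rigid points. Near $\kappa_0$, the radical of $\Lambda$ has valuation at least some $c_1>0$. Let $J$ be the maximal ideal of the Iwasawa algebra of the principal congruence subgroup of level $p^n$. Say that a vector $f$ has \emph{rate} $\theta$ if $v(J^kf)\ge\theta k-O(1)$.

Order the standard generators $g$ of this uniform group with the lower unipotent ones first, then the diagonal ones, then the upper unipotent ones. Then $J^k$ is topologically spanned by the ordered monomials of degree at least $k$ in a uniformizer of $\cO$ and the elements $g-1$.

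Let $f$ be the vector in (P2). It has some rate $\theta>0$ by Amice's theorem. Let $t=\mathrm{diag}(p^{n-1},\dots,p,1)$ at every $\fp$. The upper unipotent generators fix $tf$, and the diagonal ones act on it through $\kappa$. For a lower unipotent generator $g$ we have $t^{-1}gt-1\in J^2$. Hence $tf$ has rate $\min(2\theta,c_1)$. Integral matrices normalize $J$, and $f$ is a multiple of a sum of integral translates of $tf$. So $f$ has this rate too. Iterating, $f$ has rate $c_1$.

Choose $k$ and $f'\in J^kf$ that minimize $v(f')-c_1k/2$. Then $v(Jf')\ge v(f')+c_1/2$. By (P1), there is a fixed $e$ with $\fm_{R_\infty}^eM_\infty\subset(J,y)M_\infty$. Since $f'$ is an $R_\infty$-eigenvector with the same eigenvalues as $f$, we obtain $e\,v(x)\ge\min(c_1/2,v(y))$.
\end{proof}

\subsection{Limits in characteristic $p$}\label{lims}

Fix a nonprincipal ultrafilter on the positive integers. The phrase ``almost all $k$'' and all limits over $k$ refer to it. Let $K_k$ ($k\ge1$) be test fields of characteristic $0$ whose weights tend to $\kappa_0$. Their \emph{limit} $K$ is the ring of bounded sequences modulo the sequences whose absolute values tend to $0$. It is a test field of characteristic $p$ with weight $\kappa_0$ and value group $\mathbb R$.

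A bounded sequence of analytic functions on a closed polydisc has a coefficientwise limit on every strictly smaller polydisc. Passing to this limit respects products, evaluation and supremum norms. The same holds on annuli with discs removed. We also need a version for more general domains. Its proof is the classical argument that the Jacobian lies in the conductor.

\begin{lem}\label{montel}
Let $f_{1,k},\dots,f_{r,k}\in K_k[z_1,\dots,z_N]$ have bounded degrees and bounded coefficients, with limits $f_j$. Put
\[
\cP_k=\{|z_i|\le1,\ |f_{j,k}|\le1\},\qquad\cP=\{|z_i|<1,\ |f_j|<1\}.
\]
Let $h_k$ be analytic functions on $\cP_k$ bounded by $1$. Then there is an analytic function $h$ on $\cP$ such that $h_k(z_k)\to h(z)$ whenever points $z_k$, with values in extensions of the $K_k$, tend to a point $z$ of $\cP$.
\end{lem}

\begin{proof}
Let $S=\cO(\cP_k)$, and let $S^+$ be the image of $\cO_{K_k}\langle z,w\rangle$ under $w_j\mapsto f_{j,k}$. It suffices to show that $h_k$ lies in a bounded multiple of $S^+$.

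The special fiber of $S^+$ has dimension $N$. Choose integral linear forms $l_1,\dots,l_N$ in $z,w$ that have no common zero at infinity on it, and put $u_i=z_i+l_i^p$. Then $S^+$ is finite over $\cO_{K_k}\langle u\rangle$. The Jacobian $J$ of $(w-f,u)$ with respect to $(z,w)$ is $\pm1+O(|p|)$. So for almost all $k$ it is a unit of $S^+$, and $S$ is finite \'etale over $K_k\langle u\rangle$.

Replace the derivatives in $J$ by divided differences. This gives an element $\sum a_l\otimes b_l$ of $S\otimes_{K_k\langle u\rangle}S$, represented by a polynomial with bounded coefficients. It annihilates the diagonal ideal and restricts to $J$ on the diagonal. Therefore $Jh_k=\sum\mathrm{Tr}(h_ka_l)b_l$. The claim follows, since traces of power-bounded functions lie in $\cO_{K_k}\langle u\rangle$.
\end{proof}

\begin{lem}\label{liftpt}
Let $\fq$ be a minimal prime of $R'$. Every continuous $\cO$-algebra map $R'/\fq\to K$ is a limit of such maps $R'/\fq\to K_k$.
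\end{lem}

\begin{proof}
The domain $R'/\fq$ is finite over a power series subring $\cO[[z]]$, with generators $x_j$ say. Consider the norm of $t_0+\sum t_jx_j$ to $\cO[[z]][t]$. At any point of $\cO[[z]]$ it is a product of linear forms, whose coefficient vectors are exactly the points of $R'/\fq$ above it. Lift the values of $z$ to the $K_k$ and take the limit of these factorizations.
\end{proof}

Fix a countable dense subring $\Lambda_0\subset\Lambda$ containing $\varpi$.

\begin{lem}\label{vals}
Suppose that $a_k\in K_k$ tends to $a\in K_0^\times$. Then there are $N\ge1$ and finitely many $b_j\in\Lambda_0$, nonzero at $\kappa_0$, such that $Nv(a_k)\in\sum\Z\,v(b_j)$ in $K_k$ for almost all $k$.
\end{lem}

\begin{proof}
Choose $a'$ with $|a-a'|<|a|$ that satisfies a nontrivial relation $\sum b_ja'^j=0$, where each $b_j$ that appears is as in the statement. For almost all $k$, the sum $\sum b_ja_k^j$ is then smaller than its largest term. So two of its terms have the same valuation.
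\end{proof}

\begin{defn}
A sequence of points $\nu_k\in\cX(K_k)$ is \emph{approaching} if the weights tend to $\kappa_0$ and $y(\nu_k)\to0$.
\end{defn}

By Proposition~\ref{bound}, an approaching sequence has a continuous limit $\nu:R_\infty\to K$. We put no bound on the slopes of the $\nu_k$.

\section{$(\phi,\Gamma)$-modules near the boundary}\label{pg}

In this section and the next we work at a single place $\fp$. Section~\ref{gam} studies the action of $\Gamma$ on functions. Section~\ref{per} fixes the domains that we use and relates $(\phi,\Gamma)$-modules to Galois representations. Section~\ref{fra} splits trianguline modules outside small discs, and Section~\ref{twi} defines twists.

\subsection{The action of $\Gamma$}\label{gam}

Write $Y=1+X$. We have $\phi(Y)=Y^p$, and $a\in\Gamma=\Z_p^\times$ sends $Y$ to $Y^a$. Put $\gamma_s=1+p^s\in\Gamma$ and $\gamma=\gamma_1$.

A \emph{standard domain} $\Omega$ is a closed disc, or a closed annulus centered at $0$, lying in $0<|X|<1$, from which finitely many open discs may be removed. In characteristic $p$, or when $|p|$ is small,
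\[
\cO(\Omega)=\bigoplus_{0\le b<p^s}Y^b\phi^s\cO(\Omega_s),
\]
where $\Omega_s$ is the image of $\Omega$ under $Y\mapsto Y^{p^s}$. As usual, $\phi^s\psi^s$ is the projection onto the summand $b=0$.

Let $K$ be a test field of characteristic $p$. For a nontrivial continuous character $\theta:1+p\Z_p\to K^\times$, put
\[
\Sigma(\theta)=\{X:\ 1+X=\theta(\gamma)^a\text{ for some }a\in\Q_p^\times\}.
\]
The next lemma is a variant of a calculation of Cherbonnier and Colmez \cite{CC}.

\begin{lem}\label{gamma}
Let $\Omega$ be a standard domain over $K$, and let $s$ be large.
\begin{enumerate}
\item If $\Omega$ avoids $\Sigma(\theta)$, then $\gamma_s-\theta(\gamma_s)$ is bijective on $\cO(\Omega)$. At each Shilov point $\xi$ we have $|f|_\xi\le C|(\gamma_s-\theta(\gamma_s))f|_\xi$ on the completed residue field. Both statements hold, with uniform $s$ and $C$, for almost all terms of a sequence $(\Omega_k,\theta_k)$ tending to $(\Omega,\theta)$.
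\item The operator $\gamma_s-1$ is bijective on $\ker\psi^s$. A function $f$ for which $(\gamma_s-1)f$ is constant is itself constant. If $\Omega$ is a disc, then $\cO(\Omega)$ has no nonzero $\gamma_s$-invariant continuous functional.
\item Suppose that $\Omega$ is a disc containing a point of $\Sigma(\theta)$ with $v(X)\le v(\theta(\gamma)-1)/p$. Then $\gamma_s-\theta(\gamma_s)$ has closed image of finite positive codimension.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\gamma_s(Y^b\phi^sf)=Y^b\cdot Y^{bp^s}\phi^s(\gamma_sf)$. If $\xi$ has radius $r$, Taylor expansion gives
\begin{equation}\label{taylor}
|\phi^s(\gamma_sf-f)|_\xi\le\big(|X|_\xi^{p^s}/r\big)^{p^s}|\phi^sf|_\xi.
\end{equation}
Up to this error, $\gamma_s-\theta(\gamma_s)$ acts on the $b$th summand as multiplication by
\[
Y^{bp^s}-\theta(\gamma_s)=\big(Y^b-\theta(\gamma)^{u/p}\big)^{p^s},\qquad u=u(s)\in\Z_p^\times.
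\]

In case 1, compactness gives a positive lower bound for $|Y^b-\theta(\gamma)^{u/p}|$ on $\Omega$, uniform in $b\in\Z_p$ and $u\in\Z_p^\times$. For large $s$ the multiplier dominates the error, and a geometric series gives the inverse. Once $s$ is fixed, this uses finitely many strict inequalities, and these persist for almost all $k$.

In case 3, the same lower bound holds at the Gauss point. So each summand has the same cokernel dimension as multiplication by its multiplier. At the given point we have $Y^{b_0}=\theta(\gamma)^{u/p}$ for some $b_0\in\Z_p$. For $b\equiv b_0\pmod{p^s}$, the multiplier is smaller there than at the Gauss point, so it has a zero.

In case 2, the multiplier for $b\ne0$ is a unit of absolute value at least $|X|^{p^{2s-1}}$, which dominates \eqref{taylor}. This proves bijectivity. Apply it for all larger $s$. If $(\gamma_s-1)f$ is constant, then $f$ lies in the image of every power of $\phi$, so it is constant. An invariant functional on a disc kills $Y^b$ for all $b>0$, hence kills $1=\lim Y^{p^j}$, hence is zero.
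\end{proof}

The operator $\gamma-\theta(\gamma)$ divides $\gamma_s-\theta(\gamma_s)$ in the completed group algebra. So the bijectivity statements also hold for $\gamma$, on any $\gamma$-stable finite disjoint union of standard domains.

\subsection{Discs and periods}\label{per}

Fix a small rational number $\mu>0$. Let $A$ be the annulus $\mu/p\le v(X)\le\mu$. Let $B$ be the circle $v(X)=\mu/p$, and let $B'$ be the circle $v(X)=\mu$. A \emph{$(\phi,\Gamma)$-module} is a vector bundle $D$ on $A$ with a continuous semilinear action of $\Gamma$ and an equivariant isomorphism $\phi^*(D|_{B'})\cong D|_B$. It extends uniquely to $0<v(X)\le\mu$.

For $i<j$ put $\Sigma_{ij}=A\cap\Sigma(\kappa_{0,i}/\kappa_{0,j})$. We choose $\mu$ so that these sets avoid $B$ and $B'$ and satisfy the inequality in Lemma~\ref{gamma}(3). Each $\Sigma_{ij}$ is then a single free $\Gamma$-orbit. Non-resonance says that these compact sets are \emph{disjoint}.

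Choose a small radius that is not the distance between two points of $\bigcup\Sigma_{ij}$. Let $\Delta_{ij}$ be the finite union of the closed discs of this radius about the points of $\Sigma_{ij}$. Put $\Delta=\bigcup\Delta_{ij}$, and let $U\subset A$ be the complement of the corresponding open discs. We take the radius so small that:
\begin{itemize}
\item the $\Delta_{ij}$ are disjoint;
\item $\gamma$ stabilizes none of the discs;
\item the torsion subgroup $\Gamma_{\rm tor}$ permutes the $\gamma$-orbits of discs freely.
\end{itemize}

At the center of each disc, $Y$ is an integral power of a $p$-power root of $(\kappa_{0,i}/\kappa_{0,j})(\gamma)$. The same formulas define $U$ and $\Delta$ over any test field with weight near $\kappa_0$. Our estimates will also hold on slight enlargements of $A$, $U$ and $\Delta$, so we can take limits on the domains themselves.

For a Banach algebra $S$ over a test field, let $\Rt_S(A)$ be the completion of $S\otimes_{\Z_p}W(\cO_{\mathbb C_p^\flat})[1/[\bar X]]$ for the maximum of the two norms with $v([\bar X])=\mu$ and $v([\bar X])=\mu/p$. Define $\Rt_S(B)$ using the second norm alone.

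We apply \cite[Th.~1.1]{Be} to the universal representation over the pseudorigid affinoid $v(\fm_{R_p})\ge c/2$ in the adic spectrum of $R_p[[\varpi]]$, taking $c$ rational. For $\mu$ small, it gives a family of $(\phi,\Gamma)$-modules $D(V)$ and a Frobenius- and Galois-equivariant isomorphism
\[
P(V):D(V)\otimes\Rt(A)\cong V\otimes\Rt(A).
\]
Vector bundles on an annulus over a field are free, so $D(V)$ has a basis over a neighborhood of each point of the affinoid. Every argument below takes place near one such point, and we fix a basis there. The matrices of $\phi$, of $\Gamma$ and of $P$, and their inverses, are then bounded analytic functions of $V$, uniformly in the test field.

We also use the uniqueness in Tate--Sen descent \cite{BC,Be}. It says that a Frobenius- and Galois-equivariant map between the extensions to $\Rt_S(A)$ of two $(\phi,\Gamma)$-modules is already defined over $A$. (Descent applies where $v(X)$ is small, and the map extends to $A$ by applying $\psi$.)

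The following is a uniform form of the openness argument of Kedlaya and Liu \cite{KL}.

\begin{lem}\label{glue}
Let $D$ be a $(\phi,\Gamma)$-module over $S$, where the weight is near $\kappa_0$. Suppose given bases over $U$ and over $\Delta$, with transition matrix $\tau$, and a matrix $Q\in GL_n(\Rt_S(A))$. Let $\Phi$ and $G_g$ be the matrices of $\phi$ and of $g\in G_{\Q_p}$ in the first basis. Suppose that $\Phi$, $G_g$, $Q$ and their inverses are bounded by $C$, and that
\[
\|\tau-1\|\le\eps,\qquad\|Q\Phi-\phi(Q)\|\le\eps.
\]
If $\eps$ is small in terms of $C$, then $D$ has a global basis within $O(\eps)$ of the given bases. Moreover, some matrix $Q_1=Q+O(\eps)$ identifies $D\otimes\Rt_S(A)$ with $V\otimes\Rt_S(A)$ for a representation $V:G_{\Q_p}\to GL_n(S)$, and
\[
V(g)=QG_g\,g(Q)^{-1}+O(\eps).
\]
The implied constants depend only on $C$, and the construction commutes with evaluation at points of $S$.
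\end{lem}

\begin{proof}
A function on $U\cap\Delta$ is the sum of a function on $U$ and a function on $\Delta$, neither of larger norm. Successive approximation therefore factors $\tau$ and gives the global basis.

The map $\phi-1:\Rt_S(A)\to\Rt_S(B)$ has kernel $S$, and we claim that it has a uniformly bounded linear right inverse. Given $x\in\mathbb C_p^\flat$, solve $w^p-w=x$ with $|w|=\min(|x|,|x|^{1/p})$. The norm of $[w]$ on $A$ equals the norm of $[x]$ on $B$. The error $(\phi-1)[w]-[x]$ is smaller by a factor $|p|$, so iteration proves the claim.

Successive approximation now gives $Q_1=Q+O(\eps)$ with $Q_1\Phi=\phi(Q_1)$ in the global basis. The matrices $Q_1G_g\,g(Q_1)^{-1}$ are $\phi$-invariant, so they have entries in $S$. They define $V$.
\end{proof}

\subsection{Frames}\label{fra}

Put $z_0=X$. For each $\gamma$-orbit $o$ of discs, put $z_o=\prod(X-x)$, where $x$ runs over the centers of the discs in $o$. Then $\|\gamma z_o/z_o-1\|<1$ on $U$, and likewise for $z_0$. So the expression $\gamma z^m/z^m=\prod(\gamma z_o/z_o)^{m_o}$, including the index $0$, makes sense for a vector $m$ of $p$-adic integers.

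\begin{defn}
Let $V$ be a point of our affinoid over a test field of weight $\kappa_0$. A \emph{frame} for $V$ is a basis $e_1,\dots,e_n$ of $D(V)|_U$ with the following properties, where $\pi_i$ denotes the projector onto the line $L_i$ spanned by $e_i$.
\begin{enumerate}
\item The $\pi_i$ commute with $\phi$ and $\Gamma$.
\item We have $\gamma e_i=\kappa_{0,i}(\gamma)\,(\gamma z^{m_i}/z^{m_i})\,e_i$ for some $p$-adic vectors $m_i$, called the \emph{exponents}.
\item The projector $\pi_l$ extends over $\Delta_{ij}$ whenever $l\notin\{i,j\}$.
\end{enumerate}
The pair $i<j$ is \emph{split} if $\pi_i$, and hence $\pi_j$, also extends over $\Delta_{ij}$.
\end{defn}

\begin{prop}\label{frames}
Let $\nu_k$ be an approaching sequence, with local representations $V_k$ tending to $V$.
\begin{enumerate}
\item For almost all $k$, the bundle $D(V_k)|_U$ has a basis $e_{i,k}$ that splits the triangulation and on which $\phi$ and $\Gamma$ act through the $\delta_i$. The associated projectors are bounded independently of $k$.
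\item After rescaling the $e_{i,k}$ by constants, there are integer vectors $m_{i,k}$ such that the sections $z^{m_{i,k}}e_{i,k}$ tend to a frame for $V$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{gamma}(1), the triangulation has a unique $\gamma$-equivariant splitting over $U$, and likewise over $B$. Uniqueness makes it compatible with $\phi$ and $\Gamma$. This gives the basis, which we write $e_i$ for the moment.

Fix a Shilov point $\xi$ of $U$, and use the norm defined by our fixed basis of $D(V_k)$. Assume inductively that $e_1,\dots,e_{j-1}$ are orthogonal at $\xi$ up to a uniform constant. For $w=e_j+\sum_{i<j}f_ie_i$ we have
\[
(\gamma_s-\delta_j(\gamma_s))w=\sum_{i<j}\big(\delta_i(\gamma_s)\gamma_s-\delta_j(\gamma_s)\big)(f_i)\,e_i.
\]
The left side is $O(|w|_\xi)$. By the inductive hypothesis and Lemma~\ref{gamma}(1), each $f_ie_i$ is $O(|w|_\xi)$, and so $e_j$ is too. This completes the induction and proves part 1.

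Let $l\notin\{i,j\}$. The discs $\Delta_{ij}$ avoid every set $\Sigma$ that involves $l$. So the $l$th graded piece splits off over $\Delta_{ij}$ as well. Thus $\pi_l$ extends there, with the same bound by the maximum principle. The limits of the projectors therefore satisfy conditions 1 and 3 of the definition.

Choose a generator of the limit line $L_i$ on an enlargement of $U$, and write it as a limit of generators $f_k$ of the lines spanned by the $e_{i,k}$. The unit $f_k/e_{i,k}$ is a product of three factors: a constant, a monomial in $X$ and the $X-x$, and a unit within distance less than $1$ of $1$. The third factor and its inverse are bounded, so we may absorb it into $f_k$.

The units $\gamma f_k/f_k$ converge to a unit, so their winding numbers about the discs are bounded. Hence the exponents of the monomial vary by a bounded amount along each $\gamma$-orbit. After multiplying $f_k$ by a monomial with bounded exponents and rescaling $e_{i,k}$, we have $f_k=z^{m_{i,k}}e_{i,k}$. Condition 2 follows, with $m_i$ the $p$-adic limit of the $m_{i,k}$.
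\end{proof}

Fix one $\gamma$-orbit of discs $\Delta_{ij}^1\subset\Delta_{ij}$ for each pair $i<j$.

\begin{lem}\label{lines}
Let $V$ be framed.
\begin{enumerate}
\item For $i\ne j$, the operator $\gamma-1$ is bijective on the sections of $\Hom(L_j,L_i)$ over $U$, and over $B$. So the $\gamma$-invariant endomorphisms of $D(V)|_U$ are the constant combinations of the $\pi_i$.
\item If $i<j$ is split, then the sections of $\Hom(L_j,L_i)$ over $\Delta_{ij}^1$ admit a nonzero $\gamma$-invariant continuous functional. So do those of $\Hom(L_i,L_j)$.
\item After rescaling by constants, the frame is defined over any complete subfield that contains $K_0$ and over which $V$ is defined.
\end{enumerate}
\end{lem}

\begin{proof}
For integral exponents, part 1 follows from Lemma~\ref{gamma} after conjugating by $z^m$. The bound for the inverse of $\gamma_s-1$ does not depend on $m$, because it holds at each Shilov point separately. General exponents follow by approximation.

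For part 2, take one disc, with centered coordinate $z$, and let $\gamma'=\gamma^{p^a}$ generate its stabilizer. Compare $e_i$ with a generator of $L_i$ on the disc, and factor their ratio on the boundary circle. For a suitable generator, $\gamma'$ then acts through $\kappa_{0,i}(\gamma')c$, where $c$ is a unit on the disc of the form
\[
c=(\gamma'z/z)^m\,\gamma'u/u.
\]
Here $m\in\Z_p$, and $u-1$ is a series in negative powers of $z$ of norm less than $1$.

The form $\omega=m\,dz/z+du/u$ is purely polar, and $(\gamma'-1)\omega=dc/c$ is holomorphic. So $f\mapsto\Res(f\omega)$ is an invariant functional on the disc. By Lemma~\ref{gamma}(2), $\omega=0$. Thus $p\mid m$, and $u$ is a series in $z^p$. It follows that $c=\phi(c_1)$, with $c_1$ of the same form on the image disc. Repeating this, we get $m=0$ and $u=1$, so $c=1$.

The same applies to $L_j$. By Lemma~\ref{gamma}(3), the $\gamma_s$-coinvariants of $\Hom(L_j,L_i)$ on the disc are nonzero, Hausdorff and finite-dimensional. The stabilizer acts on them through a finite $p$-group in characteristic $p$, so its coinvariants are nonzero too. Summing the resulting functional over the orbit proves part 2.

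For part 3, condition 2 of the definition is a linear equation for $e_i$ defined over the subfield. Its solutions form a line, by part 1. The coefficients of $e_i$ span a Banach space of countable type over the subfield. Applying a suitable continuous functional to them gives a nonzero solution over the subfield.
\end{proof}

\subsection{Twists}\label{twi}

Let $D$ be framed, or trianguline with weight near $\kappa_0$, so that it has projectors $\pi_i$ over $U$. Let $\TT$ be the split torus with coordinates $a_1,\dots,a_n$ and $t_{ij}$ for $i<j$.

\begin{defn}
For $t\in\TT(S)$, the \emph{twist} $D^t$ is the bundle obtained by gluing $D|_U$ to each $D|_{\Delta_{ij}}$ along $1+(t_{ij}-1)\pi_i$. Its action of $\Gamma$ is that of $D$, and its Frobenius is $(\sum a_i\pi_i)\phi$.
\end{defn}

Twists compose according to the group law of $\TT$. They preserve frames, exponents and split pairs. They also preserve triangulations, and they change the $\delta_i$ only by unramified characters.

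Let $V$ be framed. Apply Lemma~\ref{glue} to $D(V)^t$, with $Q=P(V)$, over a small polydisc about $t=1$. Then conjugate the result by a matrix $h$ near $1$. This gives a bounded analytic map $\Psi_V(t,h)$ to the framed deformation space, with $\Psi_V(1,1)=V$. It comes with an isomorphism $D(V)^t\cong D(\Psi_V(t,h))$, whose matrix over $U$ is $1+O(|t-1|+|h-1|)$.

\section{Rigidity of framed representations}\label{rig}

Let $V$ be framed, over a test field $K$ of weight $\kappa_0$. Section~\ref{tan} describes the tangent space of the deformation space at $V$. Section~\ref{sec} shows that nearby framed representations with the same exponents and split pairs approach $V$ tangentially to its twists. Section~\ref{con} applies this to the conjugates of $V$.

\subsection{The tangent space}\label{tan}

Put $M=\End D(V)$. For a section $b$ over $U$, write $b_{ij}=\pi_ib\pi_j$, and regard $b_{ii}$ as a function. Write $\natural$ for $\Gamma_{\rm tor}$-invariants. Let $H^\bullet$ be the cohomology of the Herr complex
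\[
M(A)^\natural\to M(B)^\natural\oplus M(A)^\natural\xrightarrow{\ \partial\ }M(B)^\natural,
\]
whose maps are $f\mapsto((\phi-1)f,(\gamma-1)f)$ and $\partial(a,b)=(\gamma-1)a-(\phi-1)b$. Put $h^0=\dim H^0$.

\begin{lem}\label{herr}
We have $H^1=H^1(G_{\Q_p},\End V)$, and this space has dimension $n^2+h^0$. The second components of the cocycles are dense in $M(A)^\natural$.
\end{lem}

\begin{proof}
Both cohomology groups classify first-order deformations, and Lemma~\ref{glue} over the dual numbers identifies them. A Galois-equivariant map $V\to V(1)$ would give a $\gamma$-invariant section of $M$ on which $\Gamma_{\rm tor}$ acts by a nontrivial character. It vanishes by Lemma~\ref{lines}(1). The dimension now follows from local duality and the Euler characteristic formula, which hold over $K$ by base change from $R_p$ \cite{Ne}.

Next we show that $(\gamma-1)M(B)^\natural$ is dense in $M(B)^\natural$. By Lemma~\ref{lines}(1), we need only consider the diagonal components, which are copies of $\cO(B)$. By Lemma~\ref{gamma}(2), a $\gamma$-invariant continuous functional on $\cO(B)$ is unchanged by composition with $\phi^s\psi^s$ for large $s$. It therefore kills $1=\lim Y^{p^j}$. For large $s$, the operator $\psi^s$ sends any given Laurent polynomial into $K+KX^{-1}$, and it fixes $X^{-1}$. So the functional is determined by its value on $X^{-1}$, and it is a multiple of $f\mapsto\Res(f\,dY/Y)$. This vanishes on $\cO(B)^\natural$, because $\Gamma_{\rm tor}$ acts nontrivially on $dY/Y$.

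We also claim that $\partial$ has finite-dimensional cokernel. The operator $\gamma-1$ is bijective on $M(B)^{\psi=0}$, by Lemmas~\ref{gamma}(2) and \ref{lines}(1). So it suffices to treat $1-\psi:M(A)\to M(B')$. Write $f=f^-+f^+$ for the decomposition into negative and nonnegative powers of $X$, and put $s(f)=f^--(\phi f^+)^+\in M(A)$. Then
\[
(1-\psi)s(f)=f-\psi(f^-|_B)-(\phi f^+)^+|_{B'}-\psi((\phi f^+)^-).
\]
The last three terms are compact operators in $f$, which proves the claim.

Hence $\partial$ has closed and dense image, so it is surjective. Given $b$, we can choose $a$ so that $\partial(a,b)$ is arbitrarily small. By the open mapping theorem, $(a,b)$ is then close to a cocycle.
\end{proof}

For $f\in\cO(U)$, let $\Res_{ij}(f)$ be the sum of the residues of $f\,dY/Y$ on the boundary circles of $\Delta^1_{ij}$. It is $\gamma$-invariant, because $\gamma$ fixes $dY/Y$ in characteristic $p$.

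Every $\gamma$-orbit of discs has length divisible by $p$. So there is a $\Gamma_{\rm tor}$-invariant function $\eta:\Delta\to\F_p$, constant on each disc, with $(\gamma-1)\eta=1$. Summation by parts gives
\begin{equation}\label{parts}
\Res_{ij}(f)=O(\|(\gamma-1)f\|).
\end{equation}

We define \emph{obstruction functionals} on cocycles $(a,b)$ as follows.
\begin{itemize}
\item For each non-split pair, we take $\Res_{ij}(b_{ii})$.
\item For each split pair, we apply two functionals from Lemma~\ref{lines}(2), one to $b_{ij}$ and one to $b_{ji}$.
\end{itemize}
They all vanish on coboundaries.

We also define \emph{diagonal cocycles}. Take constants $a_l$ and $d_l$, and constants $t_{ij}$ that vanish for split pairs. Choose $f\in M(U)^\natural$ such that $f-t_{ij}\pi_i+\eta\sum d_l\pi_l$ extends from the boundary circles over $\Delta_{ij}$, for every pair. Then
\begin{equation}\label{diag}
\Big((\phi-1)f+\sum a_l\pi_l,\ \ (\gamma-1)f+\sum d_l\pi_l\Big)
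\end{equation}
is a cocycle. Those with all $d_l=0$ represent exactly the first-order twists.

\begin{prop}\label{count}
The common kernel in $H^1$ of the obstruction functionals consists of the classes of the diagonal cocycles.
\end{prop}

\begin{proof}
The functionals vanish on \eqref{diag}. For a non-split pair this follows from $\gamma$-invariance of the residue. For a split pair it follows because $f$ then extends over $\Delta_{ij}$. It remains to compare dimensions. Let $n_0$ be the number of non-split pairs.

The functionals are linearly independent on $M(\Delta)^\natural$. Indeed, different pairs use disjoint discs, and for a non-split pair $\pi_i$ has a nonzero polar part. By Runge's theorem and Lemma~\ref{herr}, they are independent on $H^1$. Their common kernel therefore has dimension
\[
n^2+h^0-n_0-\big(n(n-1)-2n_0\big)=n+n_0+h^0.
\]

The diagonal cocycles depend on $2n+n_0$ constants. Suppose that \eqref{diag} is the coboundary of $f_0$. Lemma~\ref{gamma}(2), applied to the diagonal entries of $f-f_0$, gives $d_l=0$. Then $f-f_0=\sum s_l\pi_l$ with constants $s_l$. This forces $a_l=0$, and $t_{ij}=s_i-s_j$ for the non-split pairs. The vectors $s$ with $s_i=s_j$ for all non-split pairs make up $H^0$. So the relations span a space of dimension at most $n-h^0$, and the classes span a space of dimension at least $n+n_0+h^0$.
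\end{proof}

\subsection{Nearby framed representations}\label{sec}

The residues do not detect the constants $d_l$, which measure a change of weight. We handle them with the following estimate.

\begin{lem}\label{quad}
Fix $C$. If $d\in K^\times$ is small enough, there is no $u\in\cO(U)$ with $\|u-1\|<1$ and $\|\gamma u-(1+d)u\|\le C|d|^2$.
\end{lem}

\begin{proof}
Choose a circle in $A$ centered at $0$ and an integer $j$ such that $\beta=|X|^{p^j}$ equals $|d|^{2/3}$ on the circle. We work at its Gauss point, which lies in $U$.

Decompose $u$ into $u_j=\phi^j\psi^ju$ and components of the form $Y^{bp^l}\phi^{l+1}(f)$, with $0<b<p$ and $0\le l<j$. These projections commute with $\gamma$ and have norm at most $\beta^{-1}$. On the image of $\phi^l$, the operator $\gamma-1$ has norm at most $|X|^{(p-1)p^l}$.

Since $p\ge3$, it follows that $\gamma-1-d$ multiplies norms on the $(b,l)$ component by exactly $|Y^{bp^{l+1}}-1|=|X|^{p^{l+1}}\ge\beta$. That component of $u$ thus has norm at most $C|d|^2\beta^{-2}=C\beta<1$. Hence $|u_j|=1$. Projecting the hypothesis onto $u_j$ gives
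\[
|d|\le\max(\beta^{p-1},\,C|d|^2\beta^{-1})\le\max(1,C)\,|d|^{4/3},
\]
which is false for small $d$.
\end{proof}

Embed the framed deformation space in a polydisc. Let $\mathcal F$ be the image of the derivative of $\Psi_V$ at $(1,1)$. It consists of the tangent vectors whose class in $H^1$ is a first-order twist.

\begin{prop}\label{secant}
Let $V'$ run through a sequence of framed representations tending to $V$, with frames tending to the frame of $V$. Suppose that they have the same exponents and split pairs as $V$. Then the distance from $V'-V$ to $\mathcal F$ is $o(|V'-V|)$.
\end{prop}

\begin{proof}
Put $\eps=|V'-V|$. Up to $O(\eps^2)$, the difference $V'-V$ is a tangent vector. Its class is represented by a cocycle $(a,b)$ of norm $O(\eps)$. After a change of basis $1+O(\eps)$, the element $\gamma$ acts on $D(V')$ as $(1+b+O(\eps^2))\gamma$. Write the frame of $V'$ as $(we_i)$, so that $w\to1$. Since the exponents agree,
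\begin{equation}\label{weq}
(1+b)\gamma(w)=w+O(\eps^2).
\end{equation}
By Lemma~\ref{lines}(1), the off-diagonal entries of $w$ are $O(\eps)$. Hence $(1+b_{ii})\gamma(w_{ii})=w_{ii}+O(\eps^2)$.

Fix a space of cocycles on which the obstruction functionals are coordinates. By Proposition~\ref{count}, $(a,b)$ is the sum of a coboundary, a diagonal cocycle with constants $d_l$, and a cocycle $(a',b')$ in this space. All three have norm $O(\eps)$. Let $\eps'$ be the norm of $(a',b')$. We must show that $\eps'$ and the $d_l$ are $o(\eps)$.

We have $b_{ii}=d_i+b'_{ii}+(\gamma-1)f_i$ with $f_i=O(\eps)$. The functions $u_i=w_{ii}(1+f_i)$ tend to $1$ and satisfy
\begin{equation}\label{ueq}
(1+d_i+b'_{ii})\gamma(u_i)=u_i+O(\eps^2).
\end{equation}

Suppose that $i<j$ is non-split. Applying $\Res_{ij}$ to \eqref{ueq} gives
\[
d_i\Res_{ij}(u_i)+\Res_{ij}(b'_{ii}\gamma u_i)=O(\eps^2).
\]
The first term is $O(\eps^2)$ by \eqref{parts}. So $\Res_{ij}(b'_{ii})=O(\eps^2)+o(\eps')$.

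Suppose that $i<j$ is split. The projector $\pi_i'=w\pi_iw^{-1}$ extends over $\Delta_{ij}$, and $\pi_i'-\pi_i=O(\eps)$ there by the maximum principle. It commutes with the action of $\gamma$ on $D(V')$, so
\[
[b,\pi_i]+(\gamma-1)(\pi_i'-\pi_i)=O(\eps^2)\quad\text{on }\Delta_{ij}.
\]
Both functionals attached to this pair are therefore $O(\eps^2)$ on $b$, and so on $b'$.

Together these estimates give $\eps'=O(\eps^2)$. Now \eqref{ueq} reads $\gamma u_i=(1-d_i)u_i+O(\eps^2)$, and Lemma~\ref{quad} gives $d_i=o(\eps)$.
\end{proof}

\subsection{Conjugates are twists}\label{con}

\begin{prop}\label{conj}
Let $\sigma_j$ be isometric automorphisms of $K$ that fix $K_0$ and tend pointwise to the identity. For large $j$ there are isomorphisms $D(V)^{t_j}\cong D(\sigma_j^{-1}V)$, where $t_j\to1$ and the matrices of the isomorphisms over $U$ tend to $1$.
\end{prop}

\begin{proof}
The conjugates $\sigma_jV$ have frames tending to that of $V$, with the same exponents and split pairs. The maps $\sigma_j\Psi_V$ are uniformly bounded, and their derivatives at $(1,1)$ tend to that of $\Psi_V$.

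Fix a linear projection onto $\mathcal F$. By the implicit function theorem, there are points $(t'_j,h'_j)\to(1,1)$ such that, for $V_j=(\sigma_j\Psi_V)(t'_j,h'_j)$, the difference $V_j-V$ projects to zero. The $V_j$ satisfy the hypotheses of Proposition~\ref{secant}. So $V_j=V$ for large $j$. Applying $\sigma_j^{-1}$ gives $\sigma_j^{-1}V=\Psi_V(t_j,h_j)$ with $(t_j,h_j)\to(1,1)$.
\end{proof}

\section{A maximum principle}\label{max}

We now consider all the places above $p$ together, and we twist at each of them. Section~\ref{rad} measures how much a Hecke eigenvalue can vary among twists on which $y$ is small. Section~\ref{van} shows that this variation tends to zero. Section~\ref{alg} combines this with rigidity. Analytic spaces are taken in the sense of Berkovich \cite{Ber}.

\subsection{Families of twists}\label{rad}

A \emph{family of twists} over a test field of characteristic $0$ is a map from a reduced affinoid $\cN$ to $\cT$ or to $\cX$ of the following kind. The triangulated $(\phi,\Gamma)$-module over $\cN$ must be isomorphic to $D^t$, for some $t\in\TT(\cN)$ and some trianguline $D$ defined over the field.

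Fix $x\in\fm_{R_\infty}$. Consider all sequences of families of twists $\cN_k\to\cX$, over test fields $K_k$ with weights tending to $\kappa_0$, together with Berkovich points $\zeta_k\in\cN_k$ such that $|y(\zeta_k)|\to0$. Let $r(x)\in[0,1]$ be the supremum over these sequences of
\[
\lim_k\ \inf_{a\in K_k}|x(\zeta_k)-a|.
\]
A diagonal argument shows that the supremum is attained.

We will bound $r(x)$ from below in the following situation. Let $\cP_k$ and $\cP$ be as in Lemma~\ref{montel}. Let $z_k\in\cP_k$ tend to $z\in\cP$, and let $\cP_k^0$ and $\cP^0$ be the connected components containing these points. Let $\Theta_k:\cP_k^0\to\cT$ be families of twists on which $v(\fm_{R_p})$ is at least a fixed positive constant. Suppose that there is a minimal prime $\fq$ such that, for almost all $k$, the component $\cT'$ containing $\Theta_k(z_k)$ gives a product \eqref{prod} contained in $\cX$.

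By Lemma~\ref{montel}, the representations underlying $\Theta_k$ have a limit $\Theta$ on $\cP^0$. Define
\[
\cA=\{y=0\}\subset\cP^0\times(\Spf R'/\fq)_K,
\]
where the second factor is the $K$-analytic space of continuous homomorphisms out of $R'/\fq$. The space $\cA$ has no boundary.

\begin{lem}\label{lower}
If $x(\cA)$ contains the Gauss point of a disc of radius $s>0$, then $s\le r(x)$.
\end{lem}

\begin{proof}
Let the center of the disc be the limit of $a_k\in K_k$. Choose test fields $K_k'\supset K_k$ and elements $x_k\in K_k'$ inducing the Gauss point of the disc of radius $s$ about $a_k$. The limit $K'$ of the $K'_k$ is algebraically closed. So $\cA$ has a $K'$-point $(z',w')$ at which $x$ takes the value $\lim x_k$.

Lift $z'$ to points $z_k'$ arbitrarily, and lift $w'$ to points $w_k'$ by Lemma~\ref{liftpt}. Apply Lemma~\ref{montel} to the idempotent of $\cP_k^0$. Its limit is $1$ at $z$, hence on $\cP^0$. So $z_k'\in\cP_k^0$ for almost all $k$, and the points $(\Theta_k(z_k'),w_k')$ belong to families of twists in $\cX$. At these points $y\to0$ and $x-x_k\to0$. Thus $r(x)\ge s$.
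\end{proof}

\subsection{Vanishing of the radius}\label{van}

\begin{prop}\label{zero}
We have $r(x)=0$ for all $x\in\fm_{R_\infty}$.
\end{prop}

\begin{proof}
Suppose that $r=r(x)>0$, and take a sequence $\zeta_k\in\cN_k$ that attains it. Viewed over larger test fields, the $\zeta_k$ form an approaching sequence. We first place them in families of bounded complexity.

Let $e_i$ be the eigenbasis over $\cN_k$, on an enlargement of $U$, that comes from the module being twisted. Its norms at the Shilov points are continuous nonvanishing functions on $\cN_k$. So are the absolute values of the coordinates of $t$. Choose $\nu_k\in\cN_k(K_k)$ so close to $\zeta_k$ that these quantities agree with their values at $\zeta_k$ up to a factor $2$, and so that $y(\nu_k)\to0$.

Proposition~\ref{frames}(1) bounds the projectors at both $\nu_k$ and $\zeta_k$. We obtain isomorphisms
\[
D(\nu_k)^{t_k}\cong D(\zeta_k)
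\]
such that $t_k^{\pm1}$, the matrices of the isomorphisms over $U$, and their inverses are all bounded. The maximum principle gives the same bounds over $\Delta$.

Pull back the basis of $D(\zeta_k)$. This gives bounded matrices $\beta_U$ and $\beta_\Delta$ that describe bases of $D(\nu_k)^{t_k}$ over $U$ and $\Delta$. With $Q=P(\zeta_k)$, they satisfy the hypotheses of Lemma~\ref{glue} with $\eps=0$ and a uniform $C$.

Fix a small $\eps>0$. Our bounds hold on enlarged domains. So we can approximate $\beta_U^{\pm1}$ and $\beta_\Delta^{\pm1}$, to any fixed accuracy, by truncating their expansions at a bounded order. Similarly, we can approximate $Q^{\pm1}$ by a combination, with bounded coefficients, of finitely many fixed matrices. Consider the affine space over $K_k$ with the following coordinates:
\begin{itemize}
\item those of $t$, and those of an approximate inverse of $t$;
\item the coefficients of the truncations of $\beta_U$, $\beta_\Delta$, $Q$ and their inverses;
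\item the entries of a matrix $h$.
\end{itemize}
Its dimension is bounded. On a large polydisc in this space we impose the following conditions, always using the approximate inverses in place of inverses.
\begin{enumerate}
\item The truncated matrices have norm at most $4C$.
\item The approximate inverses are correct to within $\eps$, and the two errors in Lemma~\ref{glue} for $D(\nu_k)^t$ are at most $\eps$.
\item The norm of $h-1$ is at most $e^{-c/2}$. So is the norm of $QG_g\,g(Q)^{-1}-\nu_k(g)$, for $g$ in a finite set of topological generators of $G_{\Q_p}$.
\end{enumerate}

Each condition bounds the norm of a polynomial map to a Banach space over $K_k$, of bounded degree and with bounded coefficients. Choose an almost orthogonal basis for the span of the coefficients. Up to a factor close to $1$, the condition then becomes a bounded number of polynomial inequalities. After rescaling the coordinates, these define domains $\cP_k$ as in Lemma~\ref{montel}.

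Apply Lemma~\ref{glue} over $\cP_k$ and conjugate by $h$. By condition 3, the result deforms the local residual representations. So we get families of twists $\Theta_k:\cP_k\to\cT$.

Evaluate at the truncation of the exact data. The matrices $Q_1$ and $P(\zeta_k)$ then give two $\phi$-invariant trivializations of the same module. They differ by a constant matrix $h=1+O(\eps)$. This gives a point $z_k$ at which $\Theta_k$ equals the image of $\zeta_k$ in $\cT$. If the truncation is accurate enough, $z_k$ satisfies all the inequalities with a fixed margin; for condition 3 we use Proposition~\ref{bound}. So its limit $z$ lies in $\cP$. Since $\zeta_k\in\cX$, we are in the situation of Lemma~\ref{lower}, and the $\zeta_k$ define a point $\zeta\in\cA$.

By the choice of the sequence, $x(\zeta)$ is the Gauss point of a disc of radius $r$ about some $a\in K$. Let $\cA'$ be a connected affinoid neighborhood of $\zeta$. Since $\zeta$ is an interior point of $\cA'$, every power-bounded function on $\cA'$ has constant reduction at $\zeta$ \cite[\S2.5]{Ber}. But $x-a$, rescaled to have absolute value $1$ at $\zeta$, has transcendental reduction there. Hence $|x-a|$ takes some value $s>r$ on $\cA'$.

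By connectedness, $x(\cA')$ contains the Gauss point of the disc of radius $s$ about $a$. This contradicts Lemma~\ref{lower}.
\end{proof}

\subsection{Algebraicity of limits}\label{alg}

\begin{thm}\label{algebraic}
The limit $\nu:R_\infty\to K$ of an approaching sequence takes its values in $K_0$.
\end{thm}

\begin{proof}
Let $K'\subset K$ be the smallest complete algebraically closed subfield containing $K_0$ and the image of $\nu$. Suppose that $K'\ne K_0$. Adjoin the coordinates of $\nu$ one at a time. We find a complete algebraically closed subfield $K''\supset K_0$ and a coordinate $x_0\notin K''$ such that $K'$ is the completed algebraic closure of $K''(x_0)$.

For large $j$, the substitution $x_0\mapsto x_0+\varpi^j$ is an isometric automorphism of the completion of $K''(x_0)$. Its extensions to $K'$ are also isometric. By continuity of roots, we can choose extensions that tend to the identity on any given finite set of algebraic elements. The field $K'$ has a countable dense set of such elements. So a diagonal argument gives automorphisms $\sigma_j$ of $K'$ over $K_0$ that tend pointwise to the identity. The points $\sigma_j^{-1}\nu$ are distinct, and they satisfy $y=0$.

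By Proposition~\ref{frames} and Lemma~\ref{lines}(3), the local representations $V$ of $\nu$ are framed over $K'$. Proposition~\ref{conj} gives isomorphisms $D(V)^{t_j}\cong D(\sigma_j^{-1}V)$, where $t_j$ and the matrices tend to $1$.

Fix a small $\eps$, and let $\cP_k$ be the polydisc $|t-1|\le\eps$, $|h-1|\le\eps^{1/2}$. Apply Lemma~\ref{glue} to $D(\nu_k)^t$ with $Q=P(\nu_k)$, and conjugate by $h$. This defines $\Theta_k$, and puts us in the situation of Lemma~\ref{lower} with $z_k=(1,1)$.

In the limit we get isomorphisms $D(V)^t\cong D(\Theta(t,1))$ with matrices $1+O(\eps)$. Comparing period matrices, we see that $\sigma_j^{-1}V=\Theta(t_j,h_j)$ with $h_j=1+O(\eps)$. Moreover, $\sigma_j^{-1}\nu$ kills $\fq$ because $\nu$ does. So infinitely many of the points $\sigma_j^{-1}\nu$ come from a single affinoid in $\cA$.

Two of them come from the same connected component of this affinoid, and some $x\in\fm_{R_\infty}$ separates them. Then $x(\cA)$ contains the Gauss point of a disc of positive radius. This contradicts Lemma~\ref{lower} and Proposition~\ref{zero}.
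\end{proof}

\section{Geometry of the eigenvariety over the boundary of weight space}\label{geom}

We first read off the slopes from winding numbers, and then deduce the decomposition.

\begin{proof}[Proof of Theorem~\ref{general}]
List the elements of $\Lambda_0$ that are nonzero at $\kappa_0$ as $b_1=\varpi,b_2,b_3,\dots$. If the theorem is false, there are rigid points $\nu_k$ of $\cE$, with weights tending to $\kappa_0$, at which $b_1,\dots,b_k$ are nonzero and
\begin{equation}\label{bad}
k!\,v(\lambda_i)\notin\Z\,v(b_1)+\dots+\Z\,v(b_k).
\end{equation}
Here $\fp$ and $i$ are the same for almost all $k$. By (P3), we can view $\nu_k$ as a point of $\cX_\infty$. We can then move it slightly into the dense open subspace $\cX$ without changing these valuations. This gives an approaching sequence.

By Proposition~\ref{frames}, the sections $f_k=z^{m_k}e_{i,k}$ tend to a member of a frame, for some integer vectors $m_k$. By Theorem~\ref{algebraic} and Lemma~\ref{lines}(3), we may assume that this frame is defined over $K_0$. On $B$ we have
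\[
\phi(f_k)=a_kf_k,\qquad a_k=\lambda_i\,\phi(z^{m_k})/z^{m_k}.
\]
The units $a_k$ therefore tend to a unit defined over $K_0$. Writing $v_B$ and $v_{B'}$ for the Gauss valuations on the two circles, we get
\[
v(\lambda_i)=v_B(a_k)+v_B(z^{m_k})-v_{B'}(z^{m_k}).
\]

The first term is the valuation of $a_k$ at any point of $B$. We choose points tending to a $K_0$-point, so that Lemma~\ref{vals} applies. The other two terms are integral combinations of $\mu/p$ and the valuations of the centers of the discs. The centers tend to elements of $K_0^\times$, so Lemma~\ref{vals} applies to them too. Hence there are fixed $N$ and $m$ with $Nv(\lambda_i)\in\sum_{j\le m}\Z\,v(b_j)$ for almost all $k$. This contradicts \eqref{bad}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and \ref{tube}]
Take $F^+=\Q$ and $\varpi=T_1$, and regard $\cW$ as a subspace of the full weight space by setting $T_n=0$. Every point of $\cZ$ comes from a point of $\cE$ \cite[Prop.~3.10.3]{Lo}.

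For Theorem~\ref{main}, let $\kappa_0$ be the valuation that reduces $f\in\cO[[T_1,\dots,T_{n-1}]]$ modulo $\fm_\cO$ and takes the degree of its lowest nonzero homogeneous part. A nontrivial $\Z_p$-power of $(1+T_i)/(1+T_j)$ differs from $1$ by a series whose lowest part is a multiple of a power of $T_i-T_j$. So $\kappa_0$ is non-resonant.

Apply Theorem~\ref{general}. We may assume that $\Omega$ is defined by conditions on the absolute values of finitely many series $f$, which include $T_1$ and the $b_j$. Let $H$ be the product of the lowest parts of their nonzero reductions and of the Galois conjugates of these. Take $r$ close to $1$, so that $v(p)$ is large on $\cW^H_{>r}$. On this region, each $f$ with nonzero reduction has the same integral valuation as at $\kappa_0$, and the remaining $f$ are as small as we wish. So $\cW^H_{>r}\subset\Omega$, and
\begin{equation}\label{discrete}
v(a_p)/v(T)\in\tfrac1N\Z
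\end{equation}
at all rigid points of $\cZ$ over it.

For Theorem~\ref{tube}, let $\kappa_0$ be the point $T_i\mapsto g_i\bmod p$. It is non-resonant by hypothesis. If $M$ is large and $r$ is close to $1$, the same argument gives \eqref{discrete} over the region in that theorem.

In both cases the region is the product of an annulus with a connected affinoid, so it is connected. Each slope of the Newton polygon of the Fredholm series of $U_p$ is a continuous function on its Berkovich space, with values in $[0,\infty]$. Rigid points are dense, so \eqref{discrete} shows that each finite slope is a constant multiple of $v(T)$. Thus the whole polygon is $v(T)$ times a fixed polygon.

The coefficients of the Fredholm series at the vertices of this polygon are therefore units. By Weierstrass preparation, each side of the polygon splits off a polynomial factor with unit leading coefficient, coprime to the complementary factor. The zero locus of the factor of slope $\alpha\,v(T)$ is the required space $Z_\alpha$.
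\end{proof}

\end{document}
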